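\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\db}{\bar\partial}
\title[Endpoint projections and atomic decompositions]{Endpoint projections and atomic decompositions for Bergman spaces on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Bergman space $A^p$, $0<p\le1$, of every bounded pseudoconvex domain in $\mathbb C^n$ has an atomic decomposition. The coefficients are point values, and the constant depends only on $n$ and $p$. In particular, $A^p$ is isomorphic to $\ell^p$. No regularity of the boundary is assumed.

We also construct a projection of $L^1$ onto $A^1$, for an arbitrary plurisubharmonic weight, whose norm is bounded in terms of $n$ alone. The main tool is a dimension-free approximation theorem for weights with Lipschitz logarithm.

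\medskip
\noindent{\bf AMS Classification Numbers}: 32A36, 32A25, 32W05, 32Q20, 46E15
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain, and write $dV$ for Lebesgue measure. For $p>0$ and a plurisubharmonic (psh) function $\varphi\not\equiv-\infty$, the Bergman space $A^p(\Omega,e^{-\varphi})$ consists of the holomorphic functions $h$ with
\begin{equation}
\|h\|_p^p=\int_\Omega|h|^pe^{-\varphi}dV<\infty .
\end{equation}
We write $A^p(\Omega)$ when $\varphi=0$. For $p=2$, orthogonality provides both a projection $P$ onto this space and series expansions of its elements. A principal reason to estimate $P$ on $L^p$ is to carry these two tools over to other exponents.

This succeeds for $1<p<\infty$ on several classes of smooth domains; see the survey \cite{Zey}. In general it does not. On the Hartogs triangle $P$ is bounded only for $4/3<p<4$ \cite{CZ}, and on irrational Hartogs triangles only for $p=2$ \cite{EM}. Huo and Wick \cite{HW} showed that $P$ fails to be of weak-type $(4/3,4/3)$ on the Hartogs triangle and of weak-type $(1,1)$ on the bidisc. See \cite{GSSW} for weak-type estimates in the plane. On a smoothly bounded domain, $P$ is never bounded on $L^1$ \cite{Dal}. One would like to know whether such failures reflect the structure of $A^p$ or only the choice of projection.

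On special domains better operators are known. Forelli and Rudin \cite{FR} found bounded projections onto $A^1$ of the ball, and the work of Bers \cite{Bers} gives them for planar domains. Coifman and Rochberg \cite{CR} obtained atomic decompositions on symmetric domains. For strongly pseudoconvex domains see Coupet \cite{Cou}, and for homogeneous Siegel domains see Calzi and Peloso \cite{CP}. The isomorphism $A^p\cong\ell^p$ on the disc goes back to \cite{LP,KT}, and Fletcher \cite{Fle} treated integrable quadratic differentials on Riemann surfaces. More recently, Chakrabarti and Edholm \cite{CE} built projections for $1<p<\infty$ on monomial polyhedra. These constructions use explicit kernels, symmetry or uniformization. On general domains, Chen and Zhang \cite{ChZ} studied the nonlinear metric projection instead.

We show that for $p\le1$ pseudoconvexity alone is enough. The following statements hold on every bounded pseudoconvex domain, in every dimension.
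\begin{enumerate}
\item For $0<p\le1$ there are points $z_k\in\Omega$ and functions $h_k\in A^p(\Omega)$ such that every $h\in A^p(\Omega)$ satisfies
\[
h=\sum_kh(z_k)h_k,\qquad\sum_k|h(z_k)|^p\|h_k\|_p^p\le C(n,p)\|h\|_p^p .
\]
(Theorem \ref{atoms})
\item For $0<p\le1$, the space $A^p(\Omega)$ is isomorphic to $\ell^p$. (Corollary \ref{iso})
\item For every psh $\varphi$ there is a linear projection of $L^1(\Omega,e^{-\varphi})$ onto $A^1(\Omega,e^{-\varphi})$ of norm at most $C(n)$. (Theorem \ref{proj})
\item In every degree, $\db$ has a linear solution operator that is bounded in the $L^1$ norms $\int_\Omega|f|_\omega\,dV$, where $\omega$ is the K\"ahler--Einstein metric. (Theorem \ref{split})
\end{enumerate}
For earlier weighted $\db$-estimates with $p\ne2$ in one variable, see \cite{FS,Bern}.

The proofs use no information about the Bergman kernel. The lower Ricci bound of the K\"ahler--Einstein metric controls the analysis on balls of radius one. The difficulty is at large distances. Weighted $L^2$ estimates give exponential decay at a rate independent of $n$, whereas a ball of radius $R$ may have volume $e^{c\sqrt nR}$. For high powers of a line bundle, the decay can be made to beat the growth, as in Lu and Zelditch \cite{LZ}. Here the power is fixed by $p$.

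We overcome this with Theorem \ref{major}. It replaces any weight with Lipschitz logarithm, however large the Lipschitz constant, by one that is comparable to it in the mean and to which H\"ormander's theorem applies. The idea of feeding a holomorphic function back into the weight of an $L^2$ estimate comes from the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP}. Extremal problems over psh weights with an integral normalization appear in Tsuji's supercanonical metric \cite{Tsu}.

Section 2 collects the known results that we use. Section 3 proves the approximation theorem, and Section 4 develops the local estimates. The projections and solution operators are constructed in Section 5, and the atomic decomposition in Section 6.

\section{Preliminaries}
Let $\psi$ be smooth and strictly psh on $\Omega$, and put $\omega=i\partial\db\psi$. We normalize the norm $|f|_\omega$ of a $(0,q)$-form so that the $d\bar z_J$ are orthonormal at points where $(\psi_{j\bar k})$ is the identity. The Riemannian metric $2\operatorname{Re}\sum\psi_{j\bar k}dz_j\,d\bar z_k$ has distance $d$, open balls $B(x,r)$ and Laplacian $\Delta$. Up to the factor $2^n$, its volume is
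\[
d\lambda=\det(\psi_{j\bar k})\,dV .
\]
Set $\beta(x,r)=\lambda(B(x,r))$. Psh functions are never identically $-\infty$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends only on $n$ and $p$ unless we say otherwise.

\begin{de}
A smooth psh function $\varphi$ on $\Omega$ is admissible if there is a smooth strictly psh $\psi$ such that $\det(\psi_{j\bar k})=e^{\psi-\varphi}$ and $\omega$ is complete.
\end{de}
In this case $\operatorname{Ric}\omega=-\omega+i\partial\db\varphi\ge-\omega$.

\begin{lem}[Cheng--Yau \cite{CY}, Mok--Yau \cite{MY}]\label{KE}
The function $\varphi=0$ is admissible on every bounded pseudoconvex domain. On a smoothly bounded strongly pseudoconvex domain, every psh $\varphi\in C^\infty(\overline\Omega)$ is admissible.
\end{lem}
The first assertion is the existence of the complete K\"ahler--Einstein metric. For the second, take a strictly psh defining function $r$ and let $\psi_0=-(n+1)\log(-r)$. The metric $\omega_0=i\partial\db\psi_0$ is complete and has bounded geometry. The equation for $\psi=\psi_0+u$ reads $(\omega_0+i\partial\db u)^n=e^{u+g}\omega_0^n$ with $g\in C^\infty(\overline\Omega)$. It is solved in \cite[Section 4]{CY}, with a metric equivalent to $\omega_0$.

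The next lemma records three consequences of completeness and the Ricci bound. They are the Bishop--Gromov inequality, the parabolic mean value inequality \cite{SC}, and Yau's Schwarz lemma \cite{Yau} applied to affine functions on $\Omega$.

\begin{lem}\label{ricci}
Suppose that $\omega$ is complete and $\operatorname{Ric}\omega\ge-\omega$.
\begin{enumerate}
\item For $0<r\le R$ we have $\beta(x,R)\le(R/r)^{2n}e^{\sqrt{2n-1}\,R}\beta(x,r)$.
\item Let $\alpha>0$, $b\ge0$ and $0<r\le1$. If $u\ge0$ is smooth and $\partial_\tau u\le\Delta u+bu$ on $B(x,r)\times(0,r^2]$, then
\[
u(x,r^2)^\alpha\le\frac{C(n,b,\alpha)}{r^2\beta(x,r)}\int_0^{r^2}\!\!\int_{B(x,r)}u^\alpha\,d\lambda\,d\tau .
\]
\item For $(0,1)$-forms, $|f|_\omega\le C(n)\operatorname{diam}(\Omega)|f|$, where the diameter and $|f|$ are Euclidean.
\end{enumerate}
\end{lem}
We will also apply part (2) to functions independent of $\tau$. The remaining lemmas do not require completeness.

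\begin{lem}[H\"ormander \cite{Hor}, Demailly \cite{Dem82}, Berndtsson--Charpentier \cite{BC}]\label{hor}
Let $\Phi-\kappa\psi$ be psh on a pseudoconvex domain, where $\kappa>0$. Let $f$ be a $\db$-closed $(0,q)$-form, $q\ge1$, with $\int|f|_\omega^2e^{-\Phi}dV<\infty$.
\begin{enumerate}
\item There is a solution of $\db u=f$ with $\int|u|_\omega^2e^{-\Phi}dV\le\kappa^{-1}\int|f|_\omega^2e^{-\Phi}dV$.
\item If $q=1$ and $w$ is a bounded smooth real function with $|\db w|_\omega^2\le\kappa$, there is a solution with $\int|u|^2e^{-\Phi-w}dV\le4\kappa^{-1}\int|f|_\omega^2e^{-\Phi-w}dV$.
\end{enumerate}
\end{lem}
To deduce (2) from (1), let $u$ be the minimal solution in $L^2(e^{-\Phi-w/2})$. Then $ue^{-w/2}$ is orthogonal to the holomorphic functions in $L^2(e^{-\Phi})$. Hence, in the norm of $L^2(e^{-\Phi-w})$,
\[
\|u\|\le\kappa^{-1/2}\|f-\tfrac12u\,\db w\|\le\kappa^{-1/2}\|f\|+\tfrac12\|u\| .
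\]

\begin{lem}[Bremermann \cite{Bre}; see also \cite{Dem92}]\label{brem}
Let $U$ be continuous and psh on a bounded pseudoconvex domain, and let $E$ be a compact subset. There are $s\ge2$ and a holomorphic map $G$ into some $\mathbb C^k$ such that $\left|s^{-1}\log|G|-U\right|\le1$ on $E$.
\end{lem}

\section{Plurisubharmonic approximation of weights}
In this section $\psi$ is any smooth strictly psh function on $\Omega$ and $\omega=i\partial\db\psi$. No relation between $\psi$ and $\varphi$ is assumed, and no constant depends on the dimension.

\begin{thm}\label{major}
Let $A,t\ge1$ and $\delta=1/(16A^2+2)$. Let $\varphi$ be psh, and let $\rho>0$ be smooth with $|\db\log\rho|_\omega\le A$. Suppose that $d\nu=\rho e^{\psi-\varphi}dV$ has finite mass. Then there is $F\ge0$ such that $\log F+(1-\delta)\psi$ is psh on $\Omega$ and
\begin{equation}\label{majoreq}
\int_\Omega\left(\frac F\rho+\Big(\frac\rho F\Big)^t\right)d\nu\le C(A,t)\,\nu(\Omega).
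\end{equation}
\end{thm}

The proof has three stages. Lemma \ref{step} absorbs a factor with small Lipschitz constant into a holomorphic map. Lemma \ref{chain} iterates this to reach an arbitrary Lipschitz constant, with a logarithmic lower bound. Lemma \ref{moment} improves that bound to a negative moment.

Fix a pseudoconvex domain $\Omega'\Subset\Omega$. In the three lemmas, all integrals are over $\Omega'$. The functions $v,w,w_0$ are real and smooth on $\Omega$, and therefore bounded on $\Omega'$. A \emph{holomorphic vector} is a holomorphic map from $\Omega'$ into some $\mathbb C^k$ that is not identically zero.

\begin{lem}\label{step}
Let $\kappa>0$, let $\Phi-\kappa\psi$ be psh on $\Omega'$, and suppose that
\[
|\db w_0|_\omega\le\sqrt\kappa/2,\qquad|\db w|_\omega\le\sqrt\kappa/16 .
\]
Let $G$ be a holomorphic vector and $s\ge1$, and assume that $d\mu=|G|^{1/s}e^{-\Phi-w_0}dV$ is a probability measure. Then there is a holomorphic vector $H$ for which $R=|H|/(e^w|G|)$ satisfies
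\[
\int R\,d\mu\le e^3,\qquad\int R^{-1}d\mu\le e^3 .
\]
\end{lem}
\begin{proof}
Let $M$ be the infimum of $\int R\,d\mu\int R^{-1}d\mu$ over all holomorphic vectors $H$. The Cauchy--Schwarz inequality and the choice $H=G$ show that $1\le M<\infty$. Choose $H$, and multiply it by a constant, so that
\[
\int R\,d\mu=\int R^{-1}d\mu=Z,\qquad Z^2\le2M .
\]
Consider the measure
\[
d\sigma=e^{-2w}|G|^{-2}R^{-1}d\mu=|G|^{1/s-1}|H|^{-1}e^{-\Phi-w_0-w}dV .
\]
The function $(1-1/s)\log|G|+\log|H|$ is psh and $|\db(w_0+w)|_\omega^2\le\kappa$. Thus Lemma \ref{hor}(2) applies to $\sigma$. Solving componentwise, we find $u$ with $\db u=\db(e^wG)$ and
\[
\int|u|^2d\sigma\le\frac4\kappa\int|\db w|_\omega^2R^{-1}d\mu\le\frac Z{64}.
\]
The map $H_1=e^wG-u$ is holomorphic, and $Y=|H_1|/(e^w|G|)$ satisfies $\int(Y-1)^2R^{-1}d\mu\le Z/64$. It follows that
\[
\int Y\,d\mu\le\Big(Z\int Y^2R^{-1}d\mu\Big)^{1/2}\le2Z,\qquad\int_{\{Y<1/2\}}R^{-1}d\mu\le\frac Z{16}.
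\]
The vector $(H,H_1)$ has ratio $R_1=(R^2+Y^2)^{1/2}$. We have $\int R_1d\mu\le3Z$ and $\int R_1^{-1}d\mu\le2+Z/16$. Therefore
\[
Z^2/2\le M\le3Z(2+Z/16),
\]
which gives $Z\le96/5<e^3$.
\end{proof}

\begin{lem}\label{chain}
Let $A,b\ge1$ and $0<\kappa\le1$. Suppose that $|\db v|_\omega\le A$ and $|\db w_0|_\omega\le\sqrt\kappa/2$, and put $\Theta=b\psi+v$. Let $\varphi$ be psh on $\Omega'$, and assume that
\[
d\nu=e^{\Theta-\kappa\psi-\varphi-w_0}dV
\]
is a probability measure. Then there is a psh function $U$ on $\Omega'$ with
\[
\int e^{U-\Theta}d\nu=1,\qquad\int(U-\Theta)\,d\nu\ge-C(A,\kappa).
\]
\end{lem}
\begin{proof}
We work with triples $(G,s,a)$, where $G$ is a holomorphic vector, $s\ge2$ and $a\ge b$. Set
\[
r=s^{-1}\log|G|-a\psi-v,\qquad\Lambda=\log\int e^rd\nu-\int r\,d\nu .
\]
We require $r$ and $e^r$ to be $\nu$-integrable. Then $\Lambda\ge0$, and $\Lambda$ does not change when $G$ is multiplied by a nonzero constant. So we may always arrange that $\int e^rd\nu=1$. It suffices to find a triple with $a=b$ and $\Lambda\le C(A,\kappa)$, and to take $U=s^{-1}\log|G|$.

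We first describe a step that decreases $a$. For a normalized triple, put $\kappa_a=a-b+\kappa$. Then
\[
d\mu=e^rd\nu=|G|^{1/s}e^{-\kappa_a\psi-\varphi-w_0}dV
\]
is a probability measure. Let $0<\eta\le\sqrt{\kappa_a}/(16A)$. Lemma \ref{step}, with $\kappa_a$ in place of $\kappa$ and $w=\eta v$, gives $H$ and $R$. Consider the triple $(H,s',a')$ with
\[
s'=s+\eta,\qquad a'=sa/s' .
\]
We will only take steps with $a'\ge b$. The new function $r'$ equals $(sr+\log R)/s'$. By Jensen's inequality,
\begin{gather*}
\int e^{r'}d\nu\le\Big(\int R^{1/s}d\mu\Big)^{s/s'}\le e^{3/s'},\\
-\int\log R\,d\nu=\int\log(e^r/R)\,d\nu+\Lambda\le3+\Lambda .
\end{gather*}
Thus $r'$ and $e^{r'}$ are integrable, and
\begin{equation}\label{rec}
\Lambda'\le\frac{(s+1)\Lambda+6}{s+\eta}.
\end{equation}

To start, put $a_*=\max\{2b,\,b+(32A)^2\}$. Choose $a\ge a_*$ so large that $a\psi+v$ is psh on a pseudoconvex neighborhood of $\overline{\Omega'}$. Lemma \ref{brem} gives a triple with $|r|\le1$, and hence $\Lambda\le2$. We have no bound for this initial $a$, and none is needed.

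As long as $a\ge a_*$, we may take $\eta=2$. Then $a'\ge a/2\ge b$, and \eqref{rec} preserves the inequality $\Lambda\le6$. Since $sa$ is constant, finitely many steps give a triple with $b\le a<a_*$ and $\Lambda\le6$.

From there we take $\eta=\eta_0:=\sqrt\kappa/(16A)$, shortening the last step so as to end exactly at $a=b$. By \eqref{rec}, each step multiplies $\Lambda+6$ by at most $1+1/s\le2$. For a full step, Bernoulli's inequality gives
\[
1+1/s\le(1+\eta_0/s)^{1/\eta_0}=(a/a')^{1/\eta_0}.
\]
The final triple therefore satisfies
\[
\Lambda+6\le24(a_*/b)^{1/\eta_0}\le24\big(1+(32A)^2\big)^{1/\eta_0}.\qedhere
\]
\end{proof}

The constant in Lemma \ref{chain} does not depend on $\varphi$. We can therefore apply the lemma again after tilting $\nu$ towards the set where the approximation is poor.

\begin{lem}\label{moment}
Under the hypotheses of Lemma \ref{chain}, for each $t\ge1$ there is a psh function $U$ on $\Omega'$ such that $R=e^{U-\Theta}$ satisfies
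\[
\int R\,d\nu=1,\qquad\int R^{-t}d\nu\le C(A,\kappa,t).
\]
\end{lem}
\begin{proof}
Let $M$ be the infimum of $(\int R\,d\nu)^t\int R^{-t}d\nu$ over all psh $U$. Jensen's inequality and the choice $U=0$ show that $1\le M<\infty$. Choose $U$ with $\int R\,d\nu=1$ and $Z:=\int R^{-t}d\nu\le2M$. The probability measure
\[
d\nu_1=Z^{-1}R^{-t}d\nu=e^{(1+t)\Theta-\kappa\psi-(\varphi+tU+\log Z)-w_0}dV
\]
has the form required in Lemma \ref{chain}, with $A$ and $b$ multiplied by $1+t$. Hence there is a psh $W$ such that $Y=e^{W/(1+t)-\Theta}$ satisfies
\[
\int Y^{1+t}d\nu_1=1,\qquad\int\log Y\,d\nu_1\ge-C_1,
\]
where $C_1=C_1(A,\kappa,t)$. The positive part of $\log Y$ has integral at most $1$, so its negative part has integral at most $C_1+1$. With $L=2^{t+2}(C_1+1)$ we obtain
\[
\nu_1\{Y<e^{-L}\}\le2^{-t-2}.
\]
Also, by H\"older's inequality,
\[
\int Y\,d\nu\le\Big(\int Y^{1+t}R^{-t}d\nu\Big)^{1/(1+t)}\Big(\int R\,d\nu\Big)^{t/(1+t)}=Z^{1/(1+t)}.
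\]
The function $R_1=R+Z^{-1/(1+t)}Y$ is a competitor, because $\log R_1+\Theta$ is psh. It satisfies $\int R_1d\nu\le2$. Splitting according to whether $Y\ge e^{-L}$, we find
\[
\int R_1^{-t}d\nu\le e^{tL}Z^{t/(1+t)}+2^{-t-2}Z .
\]
Thus $Z/2\le M\le2^te^{tL}Z^{t/(1+t)}+Z/4$, and $Z\le(2^{t+2}e^{tL})^{1+t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{major}]
First restrict to $\Omega'$, and add a constant to $\varphi$ so that $\nu(\Omega')=1$. Set
\[
\epsilon=\frac1{8A^2},\quad\kappa=\frac\epsilon2,\quad b=1+\kappa,\quad v=(1+\epsilon)\log\rho,\quad w_0=\epsilon\log\rho .
\]
Then $|\db v|_\omega\le2A$ and $|\db w_0|_\omega^2\le\epsilon^2A^2=\kappa/4$. Moreover $e^{\Theta-\kappa\psi-\varphi-w_0}=\rho e^{\psi-\varphi}$. Take $U$ and $R$ from Lemma \ref{moment}, and define $F=\rho R^{1/(1+\epsilon)}$. Since $b/(1+\epsilon)=1-\delta$, the function
\[
\log F+(1-\delta)\psi=\frac U{1+\epsilon}
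\]
is psh. Jensen's inequality gives \eqref{majoreq} on $\Omega'$. That inequality is unaffected by the normalization of $\nu$.

Now let $\Omega'$ run through a pseudoconvex exhaustion of $\Omega$. The density of $\nu$ is locally bounded below, so the psh functions $\log F+(1-\delta)\psi$ are bounded in $L^1_{\rm loc}$. A subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a psh function. Fatou's lemma finishes the proof.
\end{proof}

\section{Local estimates}
Fix $0<p\le1$ and an admissible $\varphi$, with its potential $\psi$. We regard $(0,q)$-forms as taking values in the trivial line bundle with metric $e^{-2\psi/p}$. Their pointwise norm is
\[
|f|_*=|f|_\omega e^{-\psi/p},\qquad\text{so that}\qquad|f|_*^p\,d\lambda=|f|_\omega^p\,e^{-\varphi}dV .
\]
The norms $\|\cdot\|_{L^1}$ and $\|\cdot\|_{L^2}$, adjoints, and integral kernels refer to $|\cdot|_*$ and $\lambda$.

Choose a maximal $1$-separated set $\{x_j\}$ and a Borel partition $\{E_j\}$ of $\Omega$ with $B(x_j,1/2)\subset E_j\subset B(x_j,1)$. Put $\beta_j=\beta(x_j,1)$. By Lemma \ref{ricci}(1), the balls $B(x_j,4)$ have bounded overlap, and $\beta(x,1)$ is comparable to $\beta_j$ on $B(x_j,4)$. Let $X_q$ be the space of locally integrable $(0,q)$-forms with
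\begin{equation}
[f]^p:=\sum_j\beta_j^{1-p}\Big(\int_{E_j}|f|_*\,d\lambda\Big)^p<\infty .
\end{equation}
This space is complete, $[\,\cdot\,]^p$ is subadditive, and convergence in $X_q$ implies convergence in $L^1_{\rm loc}$. For $p=1$ we have $[f]=\int|f|_\omega e^{-\varphi}dV$. If $f$ vanishes outside $B(x_j,2)$, then
\begin{equation}\label{loc}
[f]^p\lesssim\beta_j^{1-p}\|f\|_{L^1}^p\lesssim\beta_j^{1-p/2}\|f\|_{L^2}^p .
\end{equation}
Write $Z_q$ for the closed subspace of $\db$-closed forms in $X_q$.

Let $D=\sqrt2(\db+\db^*)$. Since $\omega$ is complete, $D$ is essentially self-adjoint and $e^{i\tau D}$ has propagation speed one \cite{Che}. The Weitzenb\"ock formula \cite[Section 1.4]{MM} reads $D^2=\nabla^*\nabla+\mathcal R$. On $(0,q)$-forms, each eigenvalue of $\mathcal R$ is $(2q-n)\,2/p$ plus a sum of $q$ eigenvalues of the Ricci tensor. Hence $\mathcal R\ge-C(n,p)$.

In particular, a holomorphic function satisfies $\Delta|h|_*^2\ge-C|h|_*^2$. Lemma \ref{ricci}(2), with $\alpha=p/2$, gives the last inequality in
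\begin{equation}\label{mean}
\|h\|_p^p\le[h]^p\le\sum_j\beta_j\sup_{B(x_j,2)}|h|_*^p\lesssim\|h\|_p^p .
\end{equation}
The first is H\"older's inequality. Thus $Z_0=A^p(\Omega,e^{-\varphi})$.

The next lemma follows the method of Cheeger, Gromov and Taylor \cite{CGT}.

\begin{lem}\label{kernel}
Let $g$ be a Schwartz function on $\mathbb R$ with Fourier transform supported in $[-1,1]$, and let $0<r\le1$. Then $g(rD)$ has a smooth kernel $k(x,y)$ that vanishes for $d(x,y)>r$, and
\[
\int|k(x,y)|_*^2\,d\lambda(y)\lesssim\frac1{\beta(x,r)},\qquad\int|k(x,y)|_*^2\,d\lambda(x)\lesssim\frac1{\beta(y,r)} .
\]
In particular, $\|g(rD)f\|_{L^1}\lesssim\|f\|_{L^1}$ and $[g(rD)f]\lesssim[f]$. The constants may depend on $g$, but not on $r$.
\end{lem}
\begin{proof}
Smoothness follows from ellipticity. The support property follows from Fourier inversion and finite propagation speed. For $f\in L^2$, the function $u=|e^{-\tau D^2}f|_*^2$ satisfies $\partial_\tau u\le\Delta u+Cu$ and $\int u\,d\lambda\le\|f\|_{L^2}^2$. Parts (1) and (2) of Lemma \ref{ricci} give
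\[
|e^{-\tau r^2D^2}f(x)|_*\lesssim(1+\tau^{-n/2})\,\beta(x,r)^{-1/2}\|f\|_{L^2}
\]
for $0<\tau\le1$. The semigroup property extends this to all $\tau>0$. Integrating against $\tau^{n-1}e^{-\tau}d\tau$, we get
\[
|(1+r^2D^2)^{-n}f(x)|_*\lesssim\beta(x,r)^{-1/2}\|f\|_{L^2}.
\]
Since $(1+\xi^2)^ng(\xi)$ is bounded, $g(rD)$ satisfies the same estimate. This is the first kernel bound, and the second follows by taking adjoints. The Cauchy--Schwarz inequality gives $\int|k(x,y)|_*d\lambda(x)\lesssim1$, and hence the $L^1$ bound. For the last bound, apply \eqref{loc} to each $g(rD)(1_{E_j}f)$ and sum.
\end{proof}

Fix an integer $M\ge1+2/p$. Fix also a real even Schwartz function $\gamma_0$, with $\gamma_0(0)=1$ and Fourier transform supported in $[-1/M,1/M]$. Set
\[
\gamma=\gamma_0^M,\qquad S_0=\gamma_0(D),\qquad S=\gamma(D)=S_0^M .
\]
Even functions of $D$ preserve the degree and commute with $\db$. The operators in Lemma \ref{kernel} are properly supported, so they act on currents, and these properties persist there. Writing $S=S_0S_0^{M-1}$ and using the two kernel bounds, we obtain
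\begin{equation}\label{sup}
|S(x,y)|_*\lesssim\beta(x,1)^{-1},\qquad S(x,y)=0\quad\text{for }d(x,y)>1 .
\end{equation}

\begin{lem}\label{homotopy}
The operators $S:X_q\to X_q$ and $\db S:X_q\to X_{q+1}$ have norm $\lesssim1$. Every holomorphic function satisfies $Sh=h$. For $q\ge1$ there is a linear operator $T:X_q\to X_{q-1}$ of norm $\lesssim1$ such that
\begin{equation}\label{hom}
f-Sf=\db Tf\qquad\text{for }f\in Z_q .
\end{equation}
\end{lem}
\begin{proof}
The first assertion follows from Lemma \ref{kernel}, applied to $\gamma(\xi)$ and $\xi\gamma(\xi)$. The function
\[
\theta(\xi)=\xi^{-2}\big(\gamma(\xi/2)-\gamma(\xi)\big)
\]
is even and Schwartz. By the Paley--Wiener theorem, its Fourier transform is supported in $[-1,1]$. Put $T_r=2r^2\db^*\theta(rD)$. This is the degree-lowering part of $\sqrt2\,r\,(rD)\theta(rD)$, so $[T_rf]\lesssim r[f]$. For a closed form $f$,
\[
\gamma(rD/2)f-\gamma(rD)f=r^2D^2\theta(rD)f=\db T_rf .
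\]

As $r\to0$, we have $\gamma(rD)f\to f$ in $L^1_{\rm loc}$. For test forms this follows from the spectral theorem and the support property. It extends to locally integrable forms by the uniform $L^1$ bound. Summing over $r=2^{-k}$, $k\ge0$, proves \eqref{hom} with $T=\sum_kT_{2^{-k}}$. On functions $T_r=0$, and the same argument gives $Sh=h$.
\end{proof}

We took $S$ to be a high power so that it factors through $\ell^p$.

\begin{lem}\label{factor}
For each $q$ there are linear functionals $c_k$ on $X_q$ and forms $b_k\in X_q$ with $[b_k]=1$ such that
\[
Sf=\sum_kc_k(f)b_k,\qquad\sum_k|c_k(f)|^p\lesssim[f]^p .
\]
\end{lem}
\begin{proof}
Let $\chi_j$ be the indicator function of $B(x_j,2)$. By Lemma \ref{kernel}, the self-adjoint operator $\chi_jS_0\chi_j$ on $(0,q)$-forms has Hilbert--Schmidt norm $\lesssim1$. Let $\sigma_{ji}$ be its nonzero eigenvalues, with orthonormal eigenforms $e_{ji}$. These forms vanish outside $B(x_j,2)$. Since $(M-1)p\ge2$, we have $\sum_i|\sigma_{ji}|^{(M-1)p}\lesssim1$.

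Each application of $S_0$ enlarges supports by at most $1/M$. So, with $f_j=1_{E_j}f$,
\[
Sf_j=(\chi_jS_0\chi_j)^{M-1}S_0f_j=\sum_i\sigma_{ji}^{M-1}\langle S_0f_j,e_{ji}\rangle e_{ji}.
\]
Lemma \ref{kernel} and Minkowski's inequality give $\|S_0f_j\|_{L^2}\lesssim\beta_j^{-1/2}\|f_j\|_{L^1}$. By \eqref{loc}, $[e_{ji}]^p\lesssim\beta_j^{1-p/2}$. Hence
\[
\sum_i\big[\sigma_{ji}^{M-1}\langle S_0f_j,e_{ji}\rangle e_{ji}\big]^p\lesssim\beta_j^{1-p}\|f_j\|_{L^1}^p .
\]
Sum over $j$, and let the $b_k$ be the forms $e_{ji}/[e_{ji}]$.
\end{proof}

\section{Projections and solution operators for $\db$}
We keep the notation of Section 4. We first solve the $\db$-equation with a weight that depends on the datum.

\begin{lem}\label{solve}
If $q\ge1$ and $f\in Z_q$, there is $u\in X_{q-1}$ with $\db u=f$ and $[u]\lesssim[f]$.
\end{lem}
\begin{proof}
Assume that $[f]=1$. By \eqref{hom}, it is enough to solve $\db u=Sf$ with $[u]\lesssim1$. Set
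\[
a_j=\beta_j^{-1}\int_{E_j}|f|_*d\lambda,\qquad\rho_0(x)=\sum_ja_j^p\,e^{-2n\,d(x,x_j)} .
\]
Since $2n>\sqrt{2n-1}$, Lemma \ref{ricci}(1) gives $\int\rho_0\,d\lambda\lesssim\sum_ja_j^p\beta_j=1$. We have $\rho_0(x)\le e^{2n\,d(x,y)}\rho_0(y)$, so $\log\rho_0$ is finite and $2n$-Lipschitz. By \eqref{sup}, $|Sf|_*^p\lesssim\rho_0$. Smoothing $\log\rho_0$ as in \cite{GW}, we get a smooth $\rho>0$ with
\[
|\log\rho-\log\rho_0|\le1,\qquad|\db\log\rho|_\omega\le2n+1 .
\]

Apply Theorem \ref{major} with $A=2n+1$ and $t=2/p-1$. Here $d\nu=\rho\,d\lambda$. We obtain $\delta=\delta(n)>0$ and $F$ such that $\log F+(1-\delta)\psi$ is psh and
\begin{equation}\label{Fb}
\int F\,d\lambda\lesssim1,\qquad\int|Sf|_*^2F^{-t}d\lambda\lesssim\int\rho^{1+t}F^{-t}d\lambda\lesssim1 .
\end{equation}
For any form $g$,
\[
|g|_*^2F^{-t}d\lambda=|g|_\omega^2e^{-\Phi}dV,\qquad\text{where }\Phi=t(\psi+\log F)+\varphi .
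\]
The function $\Phi-t\delta\psi$ is psh. Lemma \ref{hor}(1) therefore gives a solution of $\db u=Sf$ with
\[
\sum_jI_j\lesssim1,\qquad I_j:=\int_{E_j}|u|_*^2F^{-t}d\lambda .
\]

It remains to estimate $[u]$. If $U$ is smooth and psh, then $\widetilde F=e^{U-(1-\delta)\psi}$ satisfies $\Delta\widetilde F\ge-2n\widetilde F$. Apply Lemma \ref{ricci}(2) to such functions, with $U$ decreasing to $\log F+(1-\delta)\psi$ near the closure of $B(x_j,2)$. This gives
\[
F_j:=\sup_{E_j}F\lesssim\beta_j^{-1}\int_{B(x_j,2)}F\,d\lambda .
\]
Thus $\sum_j\beta_jF_j\lesssim1$ by \eqref{Fb}. Now $(\int_{E_j}|u|_*d\lambda)^2\le I_j\beta_jF_j^t$ and $tp/2=1-p/2$. H\"older's inequality yields
\[
[u]^p\le\sum_jI_j^{p/2}(\beta_jF_j)^{1-p/2}\le\Big(\sum_jI_j\Big)^{p/2}\Big(\sum_j\beta_jF_j\Big)^{1-p/2}\lesssim1 .\qedhere
\]
\end{proof}

To obtain linear operators we descend from the top degree, where every form is closed. This is why Lemma \ref{solve} is needed in all degrees.

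\begin{thm}\label{split}
Let $0<p\le1$ and let $\varphi$ be admissible. There is a linear projection $Q_0$ of $X_0$ onto $A^p(\Omega,e^{-\varphi})$. For $1\le q\le n$ there is a linear operator $K_q:X_q\to X_{q-1}$ with $\db K_qf=f$ for all $f\in Z_q$. All these operators have norm at most $C(n,p)$.
\end{thm}
\begin{proof}
Put $N_q=2(n-q)$. We construct operators $Q_q:X_q\to Z_q$ of norm $\lesssim1$ such that
\begin{equation}\label{ind}
Q_q=S^{N_q}\quad\text{on }Z_q .
\end{equation}
Let $Q_n$ be the identity. Suppose that $Q_q$ has been constructed, with $q\ge1$, and take $c_k,b_k$ from Lemma \ref{factor}. By Lemma \ref{solve} there are $u_k\in X_{q-1}$ with $\db u_k=Q_qb_k$ and $[u_k]\lesssim1$. The operator
\[
L_qf=\sum_kc_k(f)u_k
\]
maps $X_q$ to $X_{q-1}$ with norm $\lesssim1$, and $\db L_q=Q_qS$. Define
\[
Q_{q-1}=S^{N_q+2}-L_q\,\db S .
\]
For $f\in X_{q-1}$, the form $S\db Sf$ lies in $Z_q$. Hence, by \eqref{ind},
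\[
\db Q_{q-1}f=S^{N_q+1}\db Sf-Q_qS\db Sf=0 .
\]
If $f$ is closed, then $\db Sf=0$ and $Q_{q-1}f=S^{N_q+2}f$. This completes the induction. Since $S$ fixes holomorphic functions, $Q_0$ is a projection onto $Z_0$.

Finally, put $K_q=L_q+T(I+S+\dots+S^{N_q})$. For $f\in Z_q$, equations \eqref{hom} and \eqref{ind} give
\[
\db K_qf=S^{N_q+1}f+(I-S^{N_q+1})f=f .\qedhere
\]
\end{proof}

When $p=1$, the uniformity of the constants allows us to drop admissibility.

\begin{thm}\label{proj}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain and let $\varphi$ be any psh function on $\Omega$. There is a linear projection
\[
Q:L^1(\Omega,e^{-\varphi})\to A^1(\Omega,e^{-\varphi})
\]
onto $A^1(\Omega,e^{-\varphi})$ with $\|Q\|\le C(n)$. There is also a linear operator $K$, defined on the $\db$-closed $(0,1)$-forms with coefficients in $L^1(\Omega,e^{-\varphi})$, such that $\db Kf=f$ and
\[
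\int_\Omega|Kf|e^{-\varphi}dV\le C(n)\operatorname{diam}(\Omega)\int_\Omega|f|e^{-\varphi}dV .
\]
\end{thm}
\begin{proof}
Exhaust $\Omega$ by smoothly bounded strongly pseudoconvex domains $\Omega_k\Subset\Omega$. Choose smooth psh functions $\varphi_k$ near $\overline{\Omega_k}$ that decrease to $\varphi$. By Lemma \ref{KE}, Theorem \ref{split} with $p=1$ applies to $(\Omega_k,\varphi_k)$. It gives projections $Q^{(k)}$ with
\[
\int_{\Omega_k}|Q^{(k)}f|e^{-\varphi_k}dV\le C(n)\int_\Omega|f|e^{-\varphi}dV .
\]
For each $f$, the holomorphic functions $Q^{(k)}f$ are locally uniformly bounded. Fix a free ultrafilter on $\mathbb N$, and let $Qf$ be their locally uniform limit along it. Then $Q$ is linear and fixes $A^1(\Omega,e^{-\varphi})$. For a compact set $E\subset\Omega_l$, the inequality $\varphi_k\le\varphi_l$ for $k\ge l$ gives
\[
\int_E|Qf|e^{-\varphi_l}dV\le C(n)\int_\Omega|f|e^{-\varphi}dV .
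\]
Let $l\to\infty$, and then let $E$ increase to $\Omega$.

The solution operators $K_1^{(k)}$ satisfy the stated bound on $(\Omega_k,\varphi_k)$, by Lemma \ref{ricci}(3). For closed $f$ and $k\ge l$, the differences $K_1^{(k)}f-K_1^{(l)}f$ are holomorphic and locally uniformly bounded on $\Omega_l$. Hence $K_1^{(k)}f$ converges in $L^1_{\rm loc}$ along the ultrafilter. The limit $Kf$ is linear in $f$ and solves the equation. Its estimate follows as for $Q$.
\end{proof}

\begin{rmk}
Let $p=1$ and $\varphi=0$. The operator $Q_0Sf=\sum_kc_k(f)Q_0b_k$ is also a projection onto $A^1(\Omega)$. Write $c_k(f)=\int f\,m_k\,dV$ with $m_k\in L^\infty$. Testing at Lebesgue points gives $\sum_k|m_k|\lesssim1$ almost everywhere. Thus the kernel $k(z,w)=\sum_jm_j(w)Q_0b_j(z)$ is holomorphic in $z$, reproduces $A^1(\Omega)$, and satisfies
\[
\operatorname*{ess\,sup}_{w\in\Omega}\int_\Omega|k(z,w)|\,dV(z)\le C(n).
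\]
It plays the role of the Forelli--Rudin kernels on an arbitrary bounded pseudoconvex domain.
\end{rmk}

\section{Atomic decomposition of $A^p$}
\begin{thm}\label{atoms}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain and let $0<p\le1$. Let $\varphi=0$, or more generally let $\varphi$ be admissible. There are a sequence $z_k\in\Omega$ with no accumulation point in $\Omega$ and functions $h_k\in A^p(\Omega,e^{-\varphi})$ such that every $h\in A^p(\Omega,e^{-\varphi})$ satisfies
\begin{equation}\label{atomeq}
h=\sum_kh(z_k)h_k,\qquad\|h\|_p^p\le\sum_k|h(z_k)|^p\|h_k\|_p^p\le C(n,p)\|h\|_p^p .
\end{equation}
The series converges in $A^p(\Omega,e^{-\varphi})$.
\end{thm}
\begin{proof}
We discretize the identity $h=Sh$ by Maurey's empirical method \cite{Pis}, and remove the error by a Neumann series as in \cite{CR}.

For $y\in E_j$, consider the rank one operator on $L^2$ functions given by
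\[
J_yf=S(\cdot,y)\,(Sf)(y).
\]
Its kernel vanishes outside $B(x_j,2)\times B(x_j,2)$. By Lemma \ref{kernel}, its Hilbert--Schmidt norm is $\lesssim\beta_j^{-1}$. Choose $N$ independent random points $z_{j1},\dots,z_{jN}$ in $E_j$, distributed according to normalized $\lambda$. The operator
\[
\Gamma_j=\int_{E_j}J_y\,d\lambda(y)-\frac{\lambda(E_j)}N\sum_{i=1}^NJ_{z_{ji}}
\]
has expected squared Hilbert--Schmidt norm $\lesssim1/N$. For each $j$, fix points for which $\|\Gamma_j\|_{HS}\lesssim N^{-1/2}$. A compact set meets only finitely many $E_j$, so these points do not accumulate in $\Omega$.

Put $g_{ji}=N^{-1}\lambda(E_j)S(\cdot,z_{ji})$, and for $h\in A^p(\Omega,e^{-\varphi})$ define
\[
Wh=\sum_{j,i}h(z_{ji})g_{ji}.
\]
By \eqref{loc}, \eqref{sup} and \eqref{mean},
\begin{equation}\label{W}
\sum_{j,i}[h(z_{ji})g_{ji}]^p\lesssim N^{-p}\sum_{j,i}\beta_j|h(z_{ji})|_*^p\lesssim N^{1-p}\|h\|_p^p .
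\end{equation}
Since $Sh=h$, we have $J_yh=S(\cdot,y)h(y)$, and therefore $h-Wh=\sum_j\Gamma_jh$. Using \eqref{loc} and \eqref{mean} again,
\[
[h-Wh]^p\lesssim N^{-p/2}\sum_j\beta_j^{1-p/2}\|1_{B(x_j,2)}h\|_{L^2}^p\lesssim N^{-p/2}\|h\|_p^p .
\]

Let $Q_0$ be the projection from Theorem \ref{split}. Since $h-Q_0Wh=Q_0(h-Wh)$, we can fix $N=N(n,p)$ so that
\[
\|h-Q_0Wh\|_p^p\le\tfrac12\|h\|_p^p .
\]
The Neumann series shows that $Q_0W$ is invertible on $A^p(\Omega,e^{-\varphi})$, with inverse of norm at most $2^{1/p}$. Set
\[
h_{ji}=(Q_0W)^{-1}Q_0g_{ji}.
\]
Then $h=\sum_{j,i}h(z_{ji})h_{ji}$ and $\|h_{ji}\|_p\lesssim[g_{ji}]$. The upper bound in \eqref{atomeq} follows from \eqref{W}. The lower bound is the subadditivity of $\|\cdot\|_p^p$.
\end{proof}

\begin{co}\label{iso}
For every bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ and every $0<p\le1$, the space $A^p(\Omega)$ is isomorphic to $\ell^p$. In particular, it has an unconditional basis, and its dual is isomorphic to $\ell^\infty$.
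\end{co}
\begin{proof}
Discard the indices with $h_k=0$. The map $h\mapsto(h(z_k)\|h_k\|_p)_k$ is bounded from $A^p(\Omega)$ to $\ell^p$. It has the bounded left inverse $(a_k)\mapsto\sum_ka_kh_k/\|h_k\|_p$. Thus $A^p(\Omega)$ is isomorphic to a complemented subspace of $\ell^p$. It contains the polynomials, so it is infinite dimensional. Every infinite dimensional complemented subspace of $\ell^p$ is isomorphic to $\ell^p$, by Pe\l czy\'nski \cite{Pel} for $p=1$ and by Stiles \cite{Sti} for $p<1$.
\end{proof}

\begin{rmk}
Formula \eqref{atomeq} turns existence theorems with estimates into linear operators, since it suffices to solve the problem for each $h_k$. For example, suppose that $\Omega$ is a slice of a larger domain and every element of $A^p(\Omega)$ extends with an $L^p$ bound, as in \cite{BP}. If $H_k$ is such an extension of $h_k$, then $h\mapsto\sum_kh(z_k)H_k$ is a bounded linear extension operator.
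\end{rmk}

\begin{rmk}
Our argument does not give projections onto $A^p$ for $1<p<2$. The bound for $L_q$ in Theorem \ref{split} uses the inequality $[\sum_kf_k]^p\le\sum_k[f_k]^p$, which is special to $p\le1$. For larger exponents one would also have to control the interaction between the solutions $u_k$.
\end{rmk}

\begin{thebibliography}{GSSW26}
\bibitem[BC00]{BC} B. Berndtsson and Ph. Charpentier, A Sobolev mapping property of the Bergman kernel, \emph{Math. Z.} 235 (2000), 1--10.
\bibitem[Ber65]{Bers} L. Bers, Automorphic forms and Poincar\'e series for infinitely generated Fuchsian groups, \emph{Amer. J. Math.} 87 (1965), 196--214.
\bibitem[Ber92]{Bern} B. Berndtsson, Weighted estimates for $\db$ in domains in $\mathbb C$, \emph{Duke Math. J.} 66 (1992), 239--255.
\bibitem[BP10]{BP} B. Berndtsson and M. P\u aun, Bergman kernels and subadjunction, arXiv:1002.4145.
\bibitem[Bre56]{Bre} H. J. Bremermann, On the conjecture of the equivalence of the plurisubharmonic functions and the Hartogs functions, \emph{Math. Ann.} 131 (1956), 76--86.
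\bibitem[CE23]{CE} D. Chakrabarti and L. D. Edholm, Projections onto $L^p$-Bergman spaces of Reinhardt domains, arXiv:2303.10005.
\bibitem[CGT82]{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} 17 (1982), 15--53.
\bibitem[Che73]{Che} P. R. Chernoff, Essential self-adjointness of powers of generators of hyperbolic equations, \emph{J. Funct. Anal.} 12 (1973), 401--414.
\bibitem[Cou89]{Cou} B. Coupet, D\'ecomposition atomique des espaces de Bergman, \emph{Indiana Univ. Math. J.} 38 (1989), 917--941.
\bibitem[CP20]{CP} M. Calzi and M. M. Peloso, Holomorphic function spaces on homogeneous Siegel domains, arXiv:2009.11083.
\bibitem[CR80]{CR} R. R. Coifman and R. Rochberg, Representation theorems for holomorphic and harmonic functions in $L^p$, \emph{Ast\'erisque} 77 (1980), 11--66.
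\bibitem[CY80]{CY} S.-Y. Cheng and S.-T. Yau, On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation, \emph{Comm. Pure Appl. Math.} 33 (1980), 507--544.
\bibitem[CZ16]{CZ} D. Chakrabarti and Y. E. Zeytuncu, $L^p$ mapping properties of the Bergman projection on the Hartogs triangle, \emph{Proc. Amer. Math. Soc.} 144 (2016), 1643--1653.
\bibitem[CZ21]{ChZ} B.-Y. Chen and L. Zhang, On the $p$-Bergman theory, arXiv:2106.01800.
\bibitem[Dal21]{Dal} G. M. Dall'Ara, Around $L^1$ (un)boundedness of Bergman and Szeg\"o projections, arXiv:2104.04009.
\bibitem[Dem82]{Dem82} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 457--511.
\bibitem[Dem92]{Dem92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} 1 (1992), 361--409.
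\bibitem[EM17]{EM} L. D. Edholm and J. D. McNeal, Bergman subspaces and subkernels: degenerate $L^p$ mapping and zeroes, \emph{J. Geom. Anal.} 27 (2017), 2658--2683.
\bibitem[Fle06]{Fle} A. Fletcher, Local rigidity of infinite-dimensional Teichm\"uller spaces, \emph{J. London Math. Soc.} 74 (2006), 26--40.
\bibitem[FR74]{FR} F. Forelli and W. Rudin, Projections on spaces of holomorphic functions in balls, \emph{Indiana Univ. Math. J.} 24 (1974), 593--602.
\bibitem[FS91]{FS} J. E. Forn\ae ss and N. Sibony, On $L^p$ estimates for $\db$, \emph{Proc. Sympos. Pure Math.} 52, Part 3 (1991), 129--163.
\bibitem[GSSW26]{GSSW} A. W. Green, C. B. Stockdale, B. Sweeting and N. A. Wagner, Weak-type estimates for the Bergman projection on planar domains, arXiv:2607.09642.
\bibitem[GW79]{GW} R. E. Greene and H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 47--84.
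\bibitem[H\"or65]{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, \emph{Acta Math.} 113 (1965), 89--152.
\bibitem[HW20]{HW} Z. Huo and B. D. Wick, Weak-type estimates for the Bergman projection on the polydisc and the Hartogs triangle, \emph{Bull. London Math. Soc.} 52 (2020), 891--906.
\bibitem[KT82]{KT} N. J. Kalton and D. A. Trautman, Remarks on subspaces of $H_p$ when $0<p<1$, \emph{Michigan Math. J.} 29 (1982), 163--171.
\bibitem[LP71]{LP} J. Lindenstrauss and A. Pe\l czy\'nski, Contributions to the theory of the classical Banach spaces, \emph{J. Funct. Anal.} 8 (1971), 225--249.
\bibitem[LZ13]{LZ} Z. Lu and S. Zelditch, Szeg\H o kernels and Poincar\'e series, arXiv:1309.7088.
\bibitem[MM07]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.
\bibitem[MY83]{MY} N. Mok and S.-T. Yau, Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions, \emph{Proc. Sympos. Pure Math.} 39, Part 1 (1983), 41--59.
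\bibitem[Pe\l60]{Pel} A. Pe\l czy\'nski, Projections in certain Banach spaces, \emph{Studia Math.} 19 (1960), 209--228.
\bibitem[Pis81]{Pis} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, \emph{S\'eminaire d'analyse fonctionnelle} 1980--1981, \'Ecole Polytechnique, Exp. V.
\bibitem[SC92]{SC} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, \emph{J. Differential Geom.} 36 (1992), 417--450.
\bibitem[Sti72]{Sti} W. J. Stiles, Some properties of $\ell_p$, $0<p<1$, \emph{Studia Math.} 42 (1972), 109--119.
\bibitem[Tsu11]{Tsu} H. Tsuji, Canonical singular hermitian metrics on relative canonical bundles, \emph{Amer. J. Math.} 133 (2011), 1469--1501.
\bibitem[Yau78]{Yau} S.-T. Yau, A general Schwarz lemma for K\"ahler manifolds, \emph{Amer. J. Math.} 100 (1978), 197--203.
\bibitem[Zey20]{Zey} Y. E. Zeytuncu, A survey of the $L^p$ regularity of the Bergman projection, arXiv:2005.08311.
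\end{thebibliography}
\end{document}
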